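# The Kalman condition characterizes boundary null controllability of parabolic systems on almost every domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider constant-coefficient parabolic systems in dimension $d\ge2$, with arbitrary diffusion and coupling matrices and any number of Dirichlet boundary controls. We prove that on almost every smooth domain the following holds simultaneously for all such systems, all nonempty open parts of the boundary and all times: null controllability is equivalent to the Kalman rank condition. No geometric, product-structure or non-resonance assumption is needed, and there is no minimal time. We also give an explicit domain with this property. On all these domains the nonlinear Caginalp phase-field system is locally controllable by the boundary temperature alone, for all values of the parameters. The equivalence fails in a ball, so some domains must be excluded.

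## 1. Introduction

A *domain* is a bounded connected open set $\Omega\subset\mathbb R^d$ with $C^\infty$ boundary, where $d\ge2$. Let $(e_j)$ be a real orthonormal basis of Dirichlet eigenfunctions, $-\Delta e_j=\mu_je_j$, and put
$$E_\lambda=\operatorname{span}\{e_j:\mu_j\le\lambda^2\}.$$
We write $\|\cdot\|$ for $L^2$ norms and $\nu$ for the outer normal.

Let $D,A\in\mathbb R^{n\times n}$ and $B\in\mathbb R^{n\times m}$, and assume that all eigenvalues of $D$ have positive real part. For a nonempty open set $\Gamma\subset\partial\Omega$, consider
$$\partial_ty-D\Delta y+Ay=0\ \text{ in }(0,T)\times\Omega,\qquad y|_{\partial\Omega}=\mathbf 1_\Gamma Bv,\qquad y(0)=y_0. \tag{1}$$
For $y_0\in H^{-1}(\Omega)^n$ and $v\in L^2((0,T)\times\Gamma)^m$, the solution by transposition has coefficients $y_j=\int_\Omega y\,e_j$ satisfying
$$y_j'+L_jy_j=-DB\int_\Gamma v\,\partial_\nu e_j,\qquad L_j=\mu_jD+A. \tag{2}$$
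Thus both null and approximate controllability require the Kalman condition
$$\operatorname{rank}\,[\,DB,\ L_jDB,\ \dots,\ L_j^{n-1}DB\,]=n\qquad\text{for all }j. \tag{K}$$

### 1.1. Previous results

The scalar heat equation is null controllable from any open part of the boundary in any time [15, 21]. For systems with *interior* controls, null controllability is characterized by the Kalman condition [4, 23]. Boundary control with $m<n$ is a long-standing open problem; see the survey [6]. To our knowledge, the best results are the following.

* **Dimension one.** The case $D=I$ is solved in [14, 5]. Resonances between different modes make (K) insufficient. For $D\ne I$ the minimal control time can take any value in $[0,\infty]$ [7].
* **Large control regions.** For $D=I$ and special couplings, null controllability holds under the geometric control condition for waves [1, 3].
* **Product domains.** Cylinders and rectangles are treated by separation of variables and moment methods [10, 12, 8].
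* **General $\Omega$ and $\Gamma$.** Approximate controllability is known for $D=I$ under a non-resonance condition [25].

González-Burgos and Sousa-Neto [17] proved local boundary controllability of the Caginalp phase-field system on an interval, under two arithmetic conditions on the parameters; see also [16] on the gap condition. They describe the higher-dimensional problem, linear or nonlinear, as completely open.

### 1.2. New results

A *patch* is a set $\kappa(\{|z'|<1,\ z_d=0\})\subset\partial\Omega$, where $\kappa$ is a smooth diffeomorphism from $\{|z|<2\}$ onto an open subset of $\mathbb R^d$ with $\kappa^{-1}(\Omega)=\{z_d>0\}$.

**Definition.** A patch $\Gamma$ is *separating* if, for all $1<\alpha<\beta$, all sufficiently large integers $\lambda$, and all $u\in E_\lambda$ with $\|u\|\le1$,
$$\sup_\Gamma|\partial_\nu u|\le e^{-\lambda^\beta}\quad\Longrightarrow\quad\sup_\Gamma|\partial_\nu\Delta u|\le e^{-\lambda^\alpha}. \tag{S}$$
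A domain is *separating* if every nonempty open subset of its boundary contains a separating patch.

This is a property of the scalar Laplacian alone. To say how often it holds, fix any domain $\Omega_0$. We assume $\overline{\Omega_0}\subset(-\pi,\pi)^d$; otherwise one uses a larger period below. Put
$$\mathcal X=C^\infty(\mathbb R^d/2\pi\mathbb Z^d;\mathbb R^d),\qquad \mathcal U=\{V\in\mathcal X:\sup|\nabla V|<1\},$$
where $|\nabla V|$ is the operator norm. For $V\in\mathcal U$, the map $\Phi_V=\mathrm{id}+V$ is a diffeomorphism of $\mathbb R^d$, and $\Omega_V=\Phi_V(\Omega_0)$ is a domain.

Let $X_q$, $q\in\mathbb Z^d$, be independent standard Gaussian vectors in $\mathbb R^d$, and set
$$\mathbf V(x)=\sum_{q\in\mathbb Z^d}\sigma(|q|)\,X_q\,(\cos q\cdot x+\sin q\cdot x),\qquad \sigma(r)=(r+16)^{-\log\log(r+16)}.$$
Since $\sigma$ decays faster than any power, $\mathbf V\in\mathcal X$ almost surely.

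**Theorem A.**

(a) *There is a Borel set $\mathcal S\subset\mathcal U$ such that $\Omega_V$ is separating for every $V\in\mathcal U\setminus\mathcal S$, and*
$$\mathbb P(V_0+\mathbf V\in\mathcal S)=0\qquad\text{for every }V_0\in\mathcal X.$$

(b) *The following $C^\infty$ planar domain is separating:*
$$\Big\{re^{i\vartheta}:\ 0\le r<1+\sum_{\ell\ge3}2^{-\ell\cdot\ell!}\cos\big(2^{\ell!}\vartheta\big)\Big\}.$$

Part (a) says that *almost every smooth domain is separating*, in the sense of prevalence [18]. In particular, separating domains are $C^\infty$-dense, since countably many translates of any nonempty open set cover $\mathcal X$.

**Theorem B.** *Let $\Omega$ be separating. For all $n,m,D,A,B$ as above, every nonempty open $\Gamma\subset\partial\Omega$ and every $T>0$, the following are equivalent:*

1. *system (1) is null controllable in $H^{-1}(\Omega)^n$ at time $T$;*
2. *system (1) is approximately controllable in $H^{-1}(\Omega)^n$ at time $T$;*
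3. *condition (K) holds.*

*In that case, for every integer $s\ge2$ and every $\gamma>1$, there is a null control $v\in C_c^s((0,T)\times\Gamma)^m$ with*
$$\|v\|_{C^s}\le C\exp(CT^{-\gamma})\,\|y_0\|_{H^{-1}}, \tag{3}$$
*where $C$ is independent of $T$ and $y_0$.*

The exceptional set of domains does not depend on the system, on $\Gamma$ or on $T$. For example, consider
$$\partial_ty_1=\Delta y_1,\qquad \partial_ty_2=\delta\Delta y_2+y_1,$$
with one boundary control acting on $y_1$. On a separating domain it is null controllable from any $\Gamma$, in any time, for every $\delta>0$. On an interval the answer depends on the arithmetic of $\sqrt\delta$ [7].

**Theorem C.** *Let $\Omega$ be separating and assume (K). Let $F\in C^2(\mathbb R^n;\mathbb R^n)$ satisfy $F(0)=0$ and $F'(0)=0$. Fix $\Gamma$, $T$ and $s$. If $\|y_0\|_{L^\infty}$ is small enough, there is $v\in C_c^s((0,T)\times\Gamma)^m$ such that*
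$$\partial_ty-D\Delta y+Ay=F(y),\qquad y|_{\partial\Omega}=\mathbf 1_\Gamma Bv,\qquad y(0)=y_0$$
*has a unique bounded mild solution on $[0,T]$, and $y(T)=0$.*

The phase-field system of [17] reads, in dimension $d$,
$$\begin{cases}\theta_t-\xi\Delta\theta+\frac12\rho\xi\Delta\phi+\frac\rho\tau\theta=-\frac{\rho}{4\tau}(\phi-\phi^3),\\[2pt] \phi_t-\xi\Delta\phi-\frac2\tau\theta=\frac1{2\tau}(\phi-\phi^3),\\[2pt] \theta=\mathbf 1_\Gamma v,\quad \phi=\phi_*\quad\text{on }\partial\Omega,\end{cases} \tag{4}$$
with $\phi_*\in\{-1,0,1\}$.

**Corollary D.** *Let $\Omega$ be separating. For all $\xi,\rho,\tau>0$, all $\Gamma$ and all $T>0$, the linearization of (4) at $(0,\phi_*)$ is null controllable at time $T$. Every initial state sufficiently close to $(0,\phi_*)$ in $L^\infty$ can be driven by (4) exactly to $(0,\phi_*)$ at time $T$.*

**Proposition E.** *Let $\Omega$ be a ball and $\Gamma=\partial\Omega$. For all $\rho,\tau>0$ there is $\xi>0$ such that the linearization of (4) at $(0,\pm1)$ satisfies (K) but is neither null nor approximately controllable at any time.*

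So Theorem B cannot hold on every domain. We do not classify the controllable systems on the exceptional domains, and we do not obtain (3) with $\gamma=1$.

### 1.3. The idea

Suppose that $u=\Delta u=0$ on the boundary and $\partial_\nu u=0$ on $\Gamma$. Displace $\Gamma$ by a small ripple $h$ of frequency $\Lambda$. To leading order, $\partial_\nu u$ changes by
$$-\frac{h}{2\Lambda}\,\partial_\nu\Delta u .$$
Hence the fine structure of the boundary records the unobserved quantity $\partial_\nu\Delta u$ in the observed quantity $\partial_\nu u$. We use frequencies $\Lambda$ exponentially large in $\lambda$. The number of independent ripples then far exceeds $\dim E_\lambda$, so all of $E_\lambda$ can be treated at once.

This is related to the principle that overdetermined boundary conditions force the boundary to be analytic [20]. Generic domains were used for approximate controllability by Lions and Zuazua [22]; null controllability needs quantitative estimates at all frequencies. The combination of a net with a small-ball estimate comes from random matrix theory [26].

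## 2. Proof of Theorem B

If (K) fails for some $j$, there is a nonzero $L_j^\top$-invariant subspace on which $(DB)^\top$ vanishes. For $\eta\neq0$ in it, (2) gives $\eta\cdot y_j(T)=\eta\cdot e^{-TL_j}y_j(0)$ for every control. So statements 1 and 2 both fail.

Statement 1 implies statement 2, because the states reachable from zero then include every $E_\lambda^n$. It remains to assume (K) and construct a control satisfying (3).

We may assume $T\le1$. We replace $\Gamma$ by a separating patch whose closure lies in the original control set. By Lyapunov's theorem, a linear change of unknown makes $D+D^\top$ positive definite. This change preserves (K). Then
$$|e^{-t(\mu D+A)}|\le e^{(C-c_0\mu)t}\qquad(\mu,t\ge0) \tag{5}$$
for some $c_0>0$. Extending $Bv$ into $\Omega$ and using Duhamel's formula gives, for $v\in C^2_c((0,T)\times\partial\Omega)^m$,
$$\sup_{t\le T}\|y(t)\|\le C\big(\|y_0\|+\|v\|_{C^2}\big). \tag{6}$$

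The adjoint system, written forward in time, is
$$\partial_t\varphi=D^\top\Delta\varphi-A^\top\varphi,\qquad\varphi|_{\partial\Omega}=0. \tag{7}$$

**Lemma 1 (observing all components).** *There is $C$ such that every smooth solution $\psi$ of (7) satisfies*
$$\|\psi(T)\|\le Ce^{C/T}\sup_{(0,T)\times\Gamma}|\partial_\nu\psi|\qquad(0<T\le1).$$

*Proof.* Choose a domain $\widetilde\Omega\supset\Omega$ with $\partial\Omega\cap\widetilde\Omega\subset\Gamma$ and $\omega=\widetilde\Omega\setminus\overline\Omega\ne\emptyset$. On $\widetilde\Omega$ we have the spectral inequality $\|u\|\le Ce^{C\lambda}\|u\|_{L^2(\omega)}$ for $u\in E_\lambda(\widetilde\Omega)$ [19]. By the Lebeau–Robbiano method, in the form of [9, Theorem 2.1], this inequality and the dissipation estimate (5) imply
$$\|\psi_1(T)\|\le Ce^{C/T}\|\psi_1\|_{L^2((0,T)\times\omega)} \tag{8}$$
for every solution $\psi_1$ of (7) on $\widetilde\Omega$; see also [23].

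Extend $\psi$ by zero to $\widetilde\Omega$. The extension solves (7) with the source $\zeta\mapsto\int_\Gamma D^\top\partial_\nu\psi\cdot\zeta$, which lies in $H^{-1}(\widetilde\Omega)^n$. Write it as $\psi_1+\psi_2$, where $\psi_1$ is the free solution with the same initial value. The energy estimate gives
$$\sup_t\|\psi_2(t)\|\le C\sup_{(0,T)\times\Gamma}|\partial_\nu\psi|.$$
Since $\psi_1=-\psi_2$ on $\omega$, the lemma follows from (8). ∎

Fix $\beta\in(1,2)$ and an integer $s\ge2$. Put $\Sigma_\lambda=(0,1/\lambda)\times\Gamma$ and
$$\mathcal O_\lambda(\varphi)=\sup\Big\{\iint_{\Sigma_\lambda}v\cdot(DB)^\top\partial_\nu\varphi:\ v\in C_c^\infty(\Sigma_\lambda)^m,\ \|v\|_{C^s}\le1\Big\}.$$

**Lemma 2.** *For all large integers $\lambda$, every solution of (7) with $\varphi(0)\in E_\lambda^n$ satisfies $\|\varphi(0)\|\le e^{\lambda^\beta}\mathcal O_\lambda(\varphi)$.*

*Proof.* Otherwise, along a sequence $\lambda\to\infty$, there are solutions with $\|\varphi(0)\|=1$ and $\mathcal O_\lambda(\varphi)\le e^{-\lambda^\beta}$. By (5) and elliptic regularity, each fixed derivative of $\varphi$ is bounded on $[0,1]\times\overline\Omega$ by a power of $\lambda$.

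Call a sequence of functions on $\Sigma_\lambda$ *negligible* if its supremum norm is $O(e^{-\lambda^\alpha})$ for some $\alpha>1$.

Let $f=(DB)^\top\partial_\nu\varphi$, fix $\alpha\in(1,\beta)$, and put $r=e^{-\lambda^\alpha}$. Each point of $\Sigma_\lambda$ is within $Cr$ of a coordinate ball of radius $r$ contained in $\Sigma_\lambda$. Test $f$ against the $i$-th time derivative of a bump function of integral one on that ball. This gives
$$\sup_{\Sigma_\lambda}|\partial_t^if|\le C_ir^{-d-s-i}e^{-\lambda^\beta}+C_i\lambda^{C_i}r.$$
So every $\partial_t^if$ is negligible.

Let $\mathcal K(\mu)$ be the polynomial matrix with block rows $(DB)^\top(\mu D^\top+A^\top)^i$, $0\le i<n$. By (7), we have shown that $\partial_\nu\mathcal K(-\Delta)\varphi$ is negligible.

Property (S) implies the following rule: if $u(t)\in E_\lambda$, $\|u(t)\|\le\lambda^C$ and $\partial_\nu u$ is negligible, then $\partial_\nu\Delta u$ is negligible. Applying it finitely many times shows that $\partial_\nu(\mathcal M\mathcal K)(-\Delta)\varphi$ is negligible for every fixed polynomial matrix $\mathcal M$. Choose
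$$\mathcal M=\operatorname{adj}(\mathcal K^\top\mathcal K)\,\mathcal K^\top,\qquad\text{so that}\qquad\mathcal M\mathcal K=qI,\quad q=\det(\mathcal K^\top\mathcal K).$$
By (K), the polynomial $q$ is positive at every $\mu_j$. Since $\mu_j\to\infty$, we have $\inf_jq(\mu_j)>0$.

Thus $\psi=q(-\Delta)\varphi$ solves (7), $\partial_\nu\psi$ is negligible, and $\|\psi(0)\|\ge c>0$. The generator has norm at most $C\lambda^2$ on $E_\lambda^n$, so Lemma 1 yields
$$c\le e^{C\lambda}\|\psi(1/\lambda)\|\le Ce^{C\lambda}\sup_{\Sigma_\lambda}|\partial_\nu\psi|\longrightarrow0.$$
This is a contradiction. ∎

Let $\Pi_\lambda$ be the orthogonal projection onto $E_\lambda^n$. Consider the states $\Pi_\lambda y(1/\lambda)$ reached from zero with $v\in C_c^\infty(\Sigma_\lambda)^m$ and $\|v\|_{C^s}\le1$. They form a symmetric convex set, whose support function is $\mathcal O_\lambda$ by (2). By Lemma 2, this set contains the open ball of radius $e^{-\lambda^\beta}$ in the finite-dimensional space $E_\lambda^n$. Hence for every $y_0\in L^2$ there is $v\in C_c^\infty(\Sigma_\lambda)^m$ with
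$$\Pi_\lambda y(1/\lambda)=0,\qquad\|v\|_{C^s}+\sup_{t\le1/\lambda}\|y(t)\|\le Ce^{\lambda^\beta}\|y_0\|. \tag{9}$$

We now iterate as in [21]. Let $\lambda_i=2^i\lambda_0$, with $\lambda_0$ a large integer. At step $i$, apply (9) with $\lambda=\lambda_i$, and then use no control for a time $(6/c_0)\lambda_i^{\beta-2}$. By (5), the step multiplies the norm of the state by at most $e^{-4\lambda_i^\beta}$. For $i\ge1$, the control and the state during step $i$ are therefore bounded by
$$C\exp\big((2^\beta-4)\lambda_{i-1}^\beta\big)\|y_0\|,$$
which tends to zero.

The total duration is at most $C\lambda_0^{\beta-2}$. It is less than $T/2$ if $\lambda_0=\lceil C'T^{-1/(2-\beta)}\rceil$ with $C'$ large. The concatenated control, extended by zero, is $C^s$ and drives the state to zero. Its norm is at most $\exp(CT^{-\beta/(2-\beta)})\|y_0\|$.

For $y_0\in H^{-1}$, first let the system evolve freely for a time $T/2$. By (5), $\|y(T/2)\|\le CT^{-1/2}\|y_0\|_{H^{-1}}$. Choosing $\beta$ with $\beta/(2-\beta)=\gamma$ proves (3). ∎

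## 3. Nonlinear systems and the phase-field model

**Proof of Theorem C.** Assume $T\le1$, and let $S(t)$ be the uncontrolled linear semigroup. The Dirichlet heat semigroup $e^{\zeta\Delta}$ is uniformly bounded on $L^\infty$ in each sector $|\arg\zeta|\le\vartheta_0<\pi/2$, by the complex-time Gaussian bounds [13, §3.4]. For a contour in the right half-plane surrounding the spectrum of $D$,
$$e^{tD\Delta}=\frac1{2\pi i}\oint(\zeta-D)^{-1}e^{t\zeta\Delta}\,d\zeta.$$
As $A$ is a bounded perturbation, $S(t)$ is uniformly bounded on $L^\infty$ for $t\le1$. In particular, (6) also holds with $L^\infty$ norms.

A mild solution is a solution of
$$y(t)=z(t)+\int_0^tS(t-t')F(y(t'))\,dt',$$
where $z$ is the linear solution with the same data. Bounded mild solutions are unique by Gronwall's lemma. By the contraction principle there is $\delta_0>0$ such that, if $\|z\|_\infty\le\delta_0$, a solution exists and $\|y-z\|_\infty\le C\|z\|_\infty^2$.

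We use a quadratic time iteration, as in [2]. Take consecutive intervals of lengths $T/(2i^2)$, $i\ge1$; their total length is less than $T$. Let $a_i$ be the state at the start of the $i$-th interval. On that interval use the linear null control $v_i$ for $a_i$, with linear solution $z_i$. By (3) with $\gamma=2$,
$$\|v_i\|_{C^s}+\|z_i\|_\infty\le K_i\|a_i\|_\infty,\qquad K_i=e^{C_Ti^4}.$$
Since $z_i$ vanishes at the end of the interval, $\|a_{i+1}\|_\infty\le CK_i^2\|a_i\|_\infty^2$ as long as $K_i\|a_i\|_\infty\le\delta_0$. Taking logarithms gives
$$2^{-i}\log\|a_i\|_\infty\le\tfrac12\log\|y_0\|_\infty+\sum_{l\ge1}2^{-l-1}\log(CK_l^2)=:-b.$$
If $y_0$ is small enough, then $K_ie^{-b2^i}\le\delta_0$ for all $i$, so the induction continues indefinitely.

Moreover $K_ie^{-b2^i}\to0$, so the states tend to zero in $L^\infty$ and the controls tend to zero in $C^s$. All the controls are supported in one compact subset of $\Gamma$. Extending state and control by zero completes the proof. ∎

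**Proof of Corollary D.** In the unknown $y=(\theta,\phi-\phi_*)$, system (4) has the form of Theorem C with
$$D=\begin{pmatrix}\xi&-\rho\xi/2\\0&\xi\end{pmatrix},\qquad B=\begin{pmatrix}1\\0\end{pmatrix},\qquad A_{21}=-\frac2\tau.$$
Hence $\det[DB,L_jDB]=-2\xi^2/\tau\ne0$ for all $j$, and Theorems B and C apply. ∎

**Proof of Proposition E.** Condition (K) was just checked. For $\phi_*=\pm1$,
$$A=\frac1\tau\begin{pmatrix}\rho&-\rho/2\\-2&1\end{pmatrix},\qquad\det(x-\mu D-A)=x^2-\Big(2\xi\mu+\frac{\rho+1}\tau\Big)x+\xi^2\mu^2+\frac{\xi\mu}\tau.$$
Take radial eigenfunctions $e,e'$ with eigenvalues $\mu\ne\mu'$. Choose $\xi>0$ solving the resonance equation of [17],
$$\xi^2\tau^2(\mu-\mu')^2-2\xi\rho\tau(\mu+\mu')-2\rho-1=0.$$
Then $x=\frac12(\xi(\mu+\mu')+1/\tau)$ is an eigenvalue of both $(\mu D+A)^\top$ and $(\mu'D+A)^\top$. Let $\eta,\eta'$ be corresponding eigenvectors.

Since $\partial_\nu e$ and $\partial_\nu e'$ are constant, some nonzero combination $\varphi_0=a\eta e+a'\eta'e'$ satisfies $(DB)^\top\partial_\nu\varphi_0=0$ on $\partial\Omega$. By (2), $\langle y(T),\varphi_0\rangle=e^{-xT}\langle y_0,\varphi_0\rangle$ for every control. ∎

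## 4. Moving the boundary

The rest of the paper proves Theorem A. Fix
$$k=d+5,\qquad\bar k=2k+2.$$
For an integer $R\ge2$, define the closed convex set
$$\mathcal U_R=\{V\in\mathcal X:\ \sup|\nabla V|\le1-1/R,\ \|V\|_{C^{\bar k}}\le R\}.$$
Constants may depend on $\Omega_0$, $R$ and a fixed patch, but not on $V\in\mathcal U_R$.

We identify functions on $\Omega_V$ with functions on $\Omega_0$ through $\Phi_V$. The corresponding Sobolev norms of order at most $2k$ are uniformly equivalent, and we use those of $\Omega_0$ unless stated otherwise. Let $\Delta_V$, $G_V=(-\Delta_V)^{-1}$ and $E_\lambda(V)$ be the Dirichlet Laplacian, Green operator and spectral spaces of $\Omega_V$. Using the normal derivative of $\Omega_V$, put
$$N_V^jw=\partial_\nu G_V^{\,k-j}w\qquad(0\le j<k).$$
If $u=G_V^kw$, then $N_V^0w=\partial_\nu u$ and $N_V^1w=-\partial_\nu\Delta u$.

Let $\Gamma$ be a patch of $\partial\Omega_0$. To show that $\Phi_V(\Gamma)$ is separating, it suffices to prove the following for every rational $\alpha>1$ and all large integers $\lambda$:
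$$w\in E_\lambda(V),\quad\|w\|\le1,\quad\sup_\Gamma|N_V^0w|\le e^{-\lambda^\alpha\log^3\lambda}\quad\Longrightarrow\quad\sup_\Gamma|N_V^1w|\le2e^{-\lambda^\alpha}. \tag{10}$$
Indeed, apply (10) to $w=(-\Delta)^ku/(C\lambda^{2k})$, with a rational exponent strictly between the two exponents in (S).

### 4.1. Uniform estimates

For integers $0\le s\le2k-2$, elliptic regularity bounds $G_V:H^s\to H^{s+2}\cap H^1_0$ uniformly on $\mathcal U_R$. By the trace and Sobolev theorems,
$$\|N_V^0w\|_{H^{2k-2}}+\|N_V^1w\|_{C^0}\le C\|w\|,\qquad\|N_V^jw\|_{C^1}\le C\|w\|_{H^d}\quad(0\le j<k). \tag{11}$$
For $\lambda\ge1$, elliptic regularity and domain monotonicity of the eigenvalues give
$$\|w\|_{H^d}\le C\lambda^d\|w\|\quad(w\in E_\lambda(V)),\qquad\dim E_\lambda(V)\le C\lambda^d. \tag{12}$$

The coefficients of $\Delta_V$ and of the normal derivative are smooth functions of $(x,\nabla V,\nabla^2V)$. Thus $V\mapsto\Delta_V\in\mathcal L(H^{s+2}\cap H^1_0,H^s)$ has bounded first and second derivatives on $\mathcal U_R$ with respect to the $C^{\bar k}$ norm. The same is then true of $G_V$, and of $N_V^0,N_V^1:L^2\to C^0$. Put
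$$J_{V,w}Z=\frac d{dt}\Big|_{t=0}N^0_{V+tZ}\,w.$$
For $V\in\mathcal U_R$ we obtain $\|J_{V,w}Z\|_{C^0}\le C\|Z\|_{C^{\bar k}}\|w\|$. If also $V+Z\in\mathcal U_R$, then
$$\begin{aligned}\|(N^j_{V+Z}-N^j_V)w\|_{C^0}&\le C\|Z\|_{C^{\bar k}}\|w\|\qquad(j=0,1),\\ \|(N^0_{V+Z}-N^0_V)w-J_{V,w}Z\|_{C^0}&\le C\|Z\|^2_{C^{\bar k}}\|w\|.\end{aligned} \tag{13}$$

**Lemma 3.** *Let $V,V'\in\mathcal U_R$ and $w\in E_\lambda(V)$ with $\|w\|\le1$. There is $w'\in E_{2\lambda}(V')$ with*
$$\|w'\|\le C,\qquad\|w-w'\|\le C\lambda^2\|V-V'\|_{C^2}.$$

*Proof.* Let $\Pi'$ be the spectral projection of $-\Delta_{V'}$ onto $(4\lambda^2,\infty)$. Let $a$ be its norm as a map from $E_\lambda(V)\subset L^2(\Omega_V)$ to $L^2(\Omega_{V'})$. On $E_\lambda(V)$,
$$\Pi'=G_{V'}\Pi'(-\Delta_V)+\Pi'(G_V-G_{V'})(-\Delta_V).$$
The resolvent identity gives $\|G_V-G_{V'}\|_{L^2\to L^2}\le C\|V-V'\|_{C^2}$. Hence $a\le a/4+C\lambda^2\|V-V'\|_{C^2}$. Take $w'=w-\Pi'w$. ∎

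### 4.2. The first variation

We now work on $\Omega=\Omega_V$. Write $G=G_V$, let $P$ denote harmonic extension from $\partial\Omega$, and let $\varkappa=\operatorname{div}_{\rm tan}\nu$.

**Lemma 4.** *Let $w$ be smooth and $W\in\mathcal X$, both transported to $\Omega$. Put $f_j=N_V^jw$, and write $W=h\nu+W_{\rm tan}$ on $\partial\Omega$. Then*
$$J_{V,w}W=-\sum_{j=0}^{k-1}\partial_\nu G^jP(hf_j)-\partial_\nu G^k(W\cdot\nabla w)+W_{\rm tan}\cdot\nabla f_0-\varkappa hf_0. \tag{14}$$

*Proof.* We have $\Omega_{V+tW}=(\mathrm{id}+tW)\Omega$. Let $u_j=G^{k-j}w$ for $0\le j\le k$. Let $\dot u_j$ be the derivative at $t=0$ of $G_{V+tW}^{k-j}w$, pulled back to $\Omega$, and let $u_j'=\dot u_j-W\cdot\nabla u_j$ be the shape derivative.

We have $\dot u_k=0$, and $\dot u_j=0$ on $\partial\Omega$ for $j<k$. Differentiating $-\Delta u_j=u_{j+1}$ therefore gives
$$-\Delta u_j'=u_{j+1}',\qquad u_j'|_{\partial\Omega}=-hf_j\quad(j<k),\qquad u_k'=-W\cdot\nabla w.$$
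So $u_j'=-P(hf_j)+Gu'_{j+1}$, and $\partial_\nu u_0'$ equals the first two terms of (14).

By the chain rule,
$$J_{V,w}W=\partial_\nu u_0'+\nabla^2u_0(W,\nu)+\nabla u_0\cdot\dot\nu.$$
On the boundary, $\nabla u_0=f_0\nu$ and $\dot\nu\perp\nu$. So the last term vanishes, and $\nabla^2u_0(W_{\rm tan},\nu)=W_{\rm tan}\cdot\nabla f_0$. Finally, $u_0=\Delta u_0=0$ on the boundary gives $\nabla^2u_0(\nu,\nu)=-\varkappa f_0$. ∎

When $f_0$ is small, the leading term of (14) is the one with $j=1$. It is coercive because of Green's identity
$$-\int_{\partial\Omega}g\,\partial_\nu Gz=\int_\Omega z\,Pg. \tag{15}$$

## 5. Almost every domain: proof of Theorem A(a)

Fix a patch $\Gamma\subset\partial\Omega_0$ whose chart $\kappa$ has image in $(-\pi,\pi)^d$. For a large integer $p$, set
$$\Lambda=p^6,\qquad M=p^7.$$
Let $\mathcal P_M\subset\mathcal X$ be the space of trigonometric polynomials with frequencies $|q|\le M$, with the normalized $L^2$ inner product.

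### 5.1. The first variation has many large singular values

**Lemma 5.** *For $p\ge p_0(\Omega_0,R,\Gamma)$ the following holds. Let $V\in\mathcal U_R$, let $w$ be smooth, and put $f_j=N^j_Vw$. Suppose that*
$$\|w\|_{H^d}\le p^{1/2},\qquad\sup_\Gamma|f_0|\le\Lambda^{-3},\qquad\sup_\Gamma|f_1|\ge1/p.$$
*Then there is a $p$-dimensional space $\mathcal G\subset C_c^\infty(\Gamma)$ with the following properties.*

(i) *The orthogonal projection $Q$ of $L^2(\partial\Omega_V)$ onto $\mathcal G$ satisfies $\|Qf\|\le C\Lambda^{-(2k-2)}\|f\|_{H^{2k-2}}$.*

(ii) *The adjoint of $J=J_{V,w}:\mathcal P_M\to L^2(\partial\Omega_V)$ satisfies $\|J^*g\|\ge p^{-8}\|g\|_{L^2(\partial\Omega_V)}$ for all $g\in\mathcal G$.*

*Proof.* **Construction of $\mathcal G$.** Choose $x_0\in\overline\Gamma$ with $|f_1(x_0)|\ge1/p$. In the coordinates $z'\in\mathbb R^{d-1}$, choose $p$ disjoint balls of radius $1/\Lambda$ inside $\Gamma$, with centres $z_i$ within $Cp/\Lambda$ of $x_0$. This is where $d\ge2$ is used.

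Fix a nonzero $\psi_0\in C_c^\infty(\{|z'|<1\})$ and put $\psi=\partial_1^{2k}\psi_0$. Let $\mathcal G$ be the span of the functions $\psi(\Lambda(z'-z_i))$. Then
$$\|g\|_{H^s}\le C_s\Lambda^s\|g\|\qquad(g\in\mathcal G,\ s\ge-2k). \tag{16}$$
For integers $s\ge0$ this follows from the disjointness of the supports. For $s=-2k$, write $g=\Lambda^{-2k}\partial_1^{2k}g_0$ with $\|g_0\|\le C\|g\|$. The other cases follow by interpolation. Duality now gives (i).

Fix $g\in\mathcal G$ with $\|g\|_{L^2(\partial\Omega_V)}=1$. We claim that
$$c\Lambda^{-1/2}\le\|Pg\|\le C\Lambda^{-1/2}. \tag{17}$$
By (15), $P:H^{-1/2}\to L^2$ is bounded, which gives the upper bound. For the lower bound, the trace theorem provides $z\in H^2\cap H_0^1$ with $\partial_\nu z=g$ and $\|z\|_{H^2}\le C\|g\|_{H^{1/2}}$. Then $1=\int_\Omega\Delta z\,Pg\le C\Lambda^{1/2}\|Pg\|$.

**A test deformation.** Fix $\zeta\in C_c^\infty(-1,1)$ with $\zeta(0)=1$. Let $\nu_0$ be the normal of $\Omega_V$ at the point corresponding to $x_0$. Define $W\in\mathcal X$ by
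$$W(\kappa(z))=g(z')\zeta(z_d)\,\nu_0$$
in the chart, and by zero elsewhere on the torus. On the boundary, $W=g\nu_0$ and $h=g\,\nu\cdot\nu_0$. Also $\|W\|_{H^s}\le C_s\Lambda^s$ for $s\ge0$, and so $\|W\|_\infty\le C\Lambda^d$.

We pair (14) with $g$. By (11), $\|f_j\|_{C^1}\le Cp^{1/2}$ for all $j$.

*The term $j=1$.* By (15) it equals $\int_\Omega P(hf_1)\,Pg$. Since $g$ is supported within $Cp/\Lambda$ of $x_0$,
$$|hf_1-f_1(x_0)g|\le Cp^{3/2}\Lambda^{-1}|g|.$$
By (17), this term has absolute value at least
$$cp^{-1}\Lambda^{-1}-Cp^{3/2}\Lambda^{-3/2}=cp^{-7}-Cp^{-15/2}.$$

*The terms $2\le j<k$.* We have $\|\partial_\nu G^jP(hf_j)\|_{H^2}\le C\|hf_j\|\le Cp^{1/2}$. By (16), they contribute $O(p^{1/2}\Lambda^{-2})$.

*The term containing $W\cdot\nabla w$.* Its $H^{2k-2}$ norm is at most $C\Lambda^dp^{1/2}$. By (16), it also contributes $O(p^{1/2}\Lambda^{-2})$.

*The three terms containing $f_0$.* The Dirichlet-to-Neumann map $\partial_\nu P$ is symmetric and bounded from $H^1$ to $L^2$. So these terms contribute
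$$-\int_\Gamma f_0\,\big(h\,\partial_\nu Pg+\operatorname{div}_{\rm tan}(gW_{\rm tan})+\varkappa hg\big)=O\big(\Lambda\sup_\Gamma|f_0|\big)=O(\Lambda^{-2}).$$

Altogether, $|\int g\,J_{V,w}W|\ge cp^{-7}$ for large $p$.

**Truncation.** Let $W_M$ be the orthogonal projection of $W$ onto $\mathcal P_M$. Then $\|W_M\|\le C$, and for every $s\ge\bar k+d$,
$$\|W-W_M\|_{C^{\bar k}}\le C_sM^{\bar k+d-s}\Lambda^s=C_sp^{7(\bar k+d)-s}.$$
Taking $s$ large and fixed, we get $|\int g\,JW_M|\ge cp^{-7}$ with a smaller $c$. This proves (ii) for large $p$. ∎

### 5.2. The probability estimate

Fix $R$, $\Gamma$ and a rational $\alpha>1$. For an integer $\lambda$, put
$$p=\lceil e^{\lambda^\alpha}\rceil,\qquad\varepsilon=\sigma(M).$$
We use two facts about $\varepsilon$:
$$\varepsilon=O(p^{-a})\ \text{ for every }a,\qquad\log(1/\varepsilon)=O(\lambda^\alpha\log\lambda). \tag{18}$$

Let $\mathcal B_\lambda$ be the set of $V\in\mathcal U_R$ for which there is $w\in E_\lambda(V)$ with
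$$\|w\|\le1,\qquad\sup_\Gamma|N_V^0w|\le\varepsilon^2,\qquad\sup_\Gamma|N_V^1w|\ge2/p. \tag{19}$$

This set is closed in $\mathcal X$. Indeed, if $V_i\in\mathcal B_\lambda$ and $V_i\to V$, the corresponding $w_i$ are bounded in every Sobolev space. A subsequence converges smoothly to some $w$ satisfying (19). For all $j$, the function $\Delta_V^jw$ vanishes on the boundary and $\|\Delta_V^jw\|\le C\lambda^{2j}$. Hence $w\in E_\lambda(V)$.

**Lemma 6.** *For all large $\lambda$ and every $V_0\in\mathcal X$, we have $\mathbb P(V_0+\mathbf V\in\mathcal B_\lambda)\le C/p$.*

*Proof.* Since $\sigma(|q|)\ge\varepsilon$ for $|q|\le M$, the field $V_0+\mathbf V$ has the same law as
$$V=V'+\varepsilon Z,$$
where $Z$ is a standard Gaussian vector in $\mathcal P_M$ and $V'$ is an independent random element of $\mathcal X$.

We have $\mathbb E\|Z\|_{C^s}\le CM^{d+s}$. By Markov's inequality, outside an event of probability $C/M$,
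$$\|Z\|_{C^2}\le M^{d+3},\qquad\|Z\|_{C^{\bar k}}\le M^{d+\bar k+1}. \tag{20}$$
If (20) holds and $V\in\mathcal U_R$, then $V'\in\mathcal U_{2R}$ by (18). By Fubini's theorem, it suffices to fix $V'\in\mathcal U_{2R}$ and bound the probability, over $Z$, that (20) holds and $V\in\mathcal B_\lambda$. We use the previous lemmas with $2R$ in place of $R$.

**A net.** Let $\mathcal N$ be an $\varepsilon$-net of the ball in $E_{2\lambda}(V')$ whose radius is the constant in Lemma 3. By (12) and (18), it can be chosen with
$$\log|\mathcal N|\le C\lambda^{d+\alpha}\log\lambda\le p.$$
It does not depend on $Z$.

Suppose that (20) holds and that $w$ satisfies (19). Lemma 3 gives $w'\in\mathcal N$ with
$$\|w-w'\|\le C\lambda^2\varepsilon M^{d+3}+\varepsilon\le\varepsilon M^{d+4}.$$
By (11), (13) and (18),
$$\|N^j_Vw-N^j_{V'}w'\|_{C^0}\le\varepsilon^{1/2}\qquad(j=0,1).$$
Together with (12), this shows that $(V',w')$ satisfies the hypotheses of Lemma 5. Let $\mathcal G$, $Q$ and $J$ be the objects given by that lemma. They depend on $(V',w')$ only.

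By (13),
$$N_V^0w=N_{V'}^0w'+\varepsilon JZ+N_V^0(w-w')+O\big(\varepsilon^2M^{2(d+\bar k+1)}\big)$$
in $C^0$. Apply $Q$. Since $\mathcal G\subset C_c^\infty(\Gamma)$, (19) gives $\|QN_V^0w\|\le C\varepsilon^2$. By Lemma 5(i) and (11),
$$\|QN_V^0(w-w')\|\le C\Lambda^{-(2k-2)}\varepsilon M^{d+4}=C\varepsilon p^{-5d-20}.$$
Using (18) again, we conclude that
$$\big\|QJZ+\varepsilon^{-1}QN^0_{V'}w'\big\|\le p^{-9}. \tag{21}$$

**A small-ball estimate.** Now fix any $w'\in\mathcal N$ for which $(V',w')$ satisfies the hypotheses of Lemma 5. By Lemma 5(ii), $QJZ$ is a Gaussian vector in the $p$-dimensional space $\mathcal G$, with covariance at least $p^{-16}I$. Its density is at most $(p^8/\sqrt{2\pi})^p$. A ball of radius $p^{-9}$ has volume at most $(2p^{-9})^p$. So (21) has probability at most $p^{-p}$.

Summing over $\mathcal N$ gives at most $e^pp^{-p}\le1/p$. ∎

### 5.3. Conclusion

Choose a countable family of patches as above that forms a base of the topology of $\partial\Omega_0$. Define the Borel set
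$$\mathcal S=\bigcup_{R,\,\Gamma,\,\alpha}\ \limsup_{\lambda\to\infty}\mathcal B_\lambda.$$
The union is over integers $R\ge2$, patches $\Gamma$ in this family, and rationals $\alpha>1$. By Lemma 6 and the Borel–Cantelli lemma, $\mathbb P(V_0+\mathbf V\in\mathcal S)=0$ for every $V_0$.

Let $V\in\mathcal U\setminus\mathcal S$, and choose $R$ with $V\in\mathcal U_R$. For each $\Gamma$ and $\alpha$, we have $V\notin\mathcal B_\lambda$ for all large $\lambda$. By (18), $e^{-\lambda^\alpha\log^3\lambda}\le\varepsilon^2$ for large $\lambda$, so (10) holds. Hence $\Omega_V$ is separating. ∎

## 6. The explicit domain: proof of Theorem A(b)

Let $\Omega_0$ be the unit disk, and put $\Lambda_\ell=2^{\ell!}$ and $\varepsilon_\ell=\Lambda_\ell^{-\ell}$. Choose $\chi\in C_c^\infty(\frac12,\frac32)$ with $0\le\chi\le1$, $|\chi'|\le3$ and $\chi=1$ near $1$. In polar coordinates, set
$$W_\ell(x)=\chi(r)\cos(\Lambda_\ell\vartheta)\,x,\qquad V=\sum_{\ell\ge3}\varepsilon_\ell W_\ell.$$
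The series converges in $\mathcal X$. Its sum and all its partial sums lie in one $\mathcal U_R$, and $\Omega_V$ is the stated domain. We prove (10) for an arbitrary arc $\Gamma$.

Fix $\alpha>1$. For large $\lambda$, let $\ell$ be the least index with $\Lambda_\ell\ge e^{2\lambda^\alpha}$. Write
$$\Lambda=\Lambda_\ell,\qquad\varepsilon=\varepsilon_\ell,\qquad W=W_\ell,\qquad V'=\sum_{3\le i<\ell}\varepsilon_iW_i.$$
Then $\ell\to\infty$, $\ell=O(\log\lambda)$ and $\log(1/\varepsilon)\le2\ell^2\lambda^\alpha$. Moreover $V-V'=\varepsilon W+O(\varepsilon^2)$ in $C^{\bar k}$.

Let $w$ satisfy the hypotheses of (10). Then $\sup_\Gamma|N_V^0w|\le\varepsilon^2$. Lemma 3 gives $w'\in E_{2\lambda}(V')$ with $\|w'\|\le C$ and $\|w-w'\|\le C\lambda^2\varepsilon\Lambda^2$.

Put $f_j=N^j_{V'}w'$. Each fixed derivative of $f_j$ is bounded by a power of $\lambda$. By (11) and (13), $\|N_V^jw-f_j\|_{C^0}\le\varepsilon^{1/2}$ for $j=0,1$, and
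$$f_0+\varepsilon J_{V',w'}W+N_V^0(w-w')=O(\varepsilon^{3/2})\quad\text{on }\Gamma. \tag{22}$$
In particular $\sup_\Gamma|f_0|\le2\varepsilon^{1/2}$. By interpolation on $\Gamma$, each fixed derivative of $f_0$ is $O(\lambda^C\varepsilon^{1/4})=O(\Lambda^{-3})$ there.

**Step 1: the effect of the ripple.** The operator $\partial_\nu G^jP$ is a classical pseudodifferential operator of order $1-2j$ on the boundary [11]. The operator $-\partial_\nu GP=P^*P$ has principal symbol $\int_0^\infty e^{-2|\eta|t}\,dt=1/(2|\eta|)$. The symbol estimates are uniform here, because the partial sums $V'$ converge in $C^\infty$.

If $\mathcal A$ is such an operator, of order $r_0$, the standard expansion on oscillating functions reads
$$e^{\mp i\Lambda\vartheta}\mathcal A\big(fe^{\pm i\Lambda\vartheta}\big)=\sum_{0\le l<N}\Lambda^{r_0-l}\mathcal A_l^\pm f+O\big(\Lambda^{r_0-N}\|f\|_{C^{N'}}\big).$$
Here $N'$ depends only on $N$ and $r_0$, the $\mathcal A_l^\pm$ are differential operators, and $\mathcal A_0^\pm$ is multiplication by the principal symbol.

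In (14) we have $h=b\cos\Lambda\vartheta$, where $b\ge c>0$ has uniformly bounded derivatives. Since the $\mathcal A_l^\pm$ are local, the terms containing $f_0$ are $O(\lambda^C\Lambda^{-2})$ on $\Gamma$. So are the terms with $j\ge2$. Thus (22) becomes
$$\Lambda^{-1}af_1\cos\Lambda\vartheta=-\varepsilon^{-1}f_0+\mathcal E+O(\lambda^C\Lambda^{-2})\quad\text{on }\Gamma, \tag{23}$$
where $a\ge c>0$, $\|a\|_{C^1}\le C$, and
$$\mathcal E=N_{V'}^0(W\cdot\nabla w')-\varepsilon^{-1}N_V^0(w-w').$$
By (11) and (12), $\|\mathcal E\|_{C^4}\le C\lambda^2\Lambda^2$.

**Step 2: $f_0$ varies slowly.** Put $L=\Lambda_{\ell-1}+\lambda$, so that $\ell L=\Lambda^{o(1)}$. The function $\sum_{3\le i<\ell}\varepsilon_i\cos\Lambda_i\vartheta$ and its first two derivatives are bounded by $1/10$ on the strip $|\operatorname{Im}\vartheta|\le1/\Lambda_{\ell-1}$.

Dilate the reference polar coordinates by the factor $L$ around a boundary point. For $\mu\le4\lambda^2$, the equation $-\Delta_{V'}e=\mu e$ becomes a uniformly elliptic Dirichlet problem on a half-disk, with uniformly analytic coefficients. Analytic regularity up to the boundary [24] gives, for normalized $e$ and all $s$,
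$$|\partial_\vartheta^s\partial_\nu e|\le(CL)^{s+2}s!.$$
Summing over at most $C\lambda^2$ eigenfunctions, we obtain
$$|\partial_\vartheta^sf_0|\le(CL)^{s+4}s!\qquad(s\ge0). \tag{24}$$

**Step 3: filtering.** Let $\mathcal Df(\vartheta)=\frac12\big(f(\vartheta)-f(\vartheta+\pi/\Lambda)\big)$. This operator does not increase supremum norms, and $|\mathcal D^sf|\le(2/\Lambda)^s\sup|\partial_\vartheta^sf|$. Hence $\mathcal D^{2\ell}\mathcal E=O(\lambda^2\Lambda^{-2})$. By (24),
$$|\mathcal D^{2\ell}f_0|\le(CL)^4(C\ell L/\Lambda)^{2\ell}\le\Lambda^{-3\ell/2}=\varepsilon^{3/2}.$$

Take $\vartheta_0\in(2\pi/\Lambda)\mathbb Z$ with $[\vartheta_0,\vartheta_0+2\ell\pi/\Lambda]\subset\Gamma$. The number $\mathcal D^{2\ell}(af_1\cos\Lambda\vartheta)(\vartheta_0)$ is a convex combination of values of $af_1$ on this interval. It therefore equals $(af_1)(\vartheta_0)+O(\lambda^C/\Lambda)$.

Applying $\mathcal D^{2\ell}$ to (23) now gives $|f_1(\vartheta_0)|\le C\lambda^C/\Lambda$. Every point of $\Gamma$ is within $C\ell/\Lambda$ of such a point $\vartheta_0$. Consequently, for large $\lambda$,
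$$\sup_\Gamma|N_V^1w|\le C\lambda^C\Lambda^{-1}+\varepsilon^{1/2}\le e^{-\lambda^\alpha}.$$
This proves (10) and completes the proof of Theorem A. ∎
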